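\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Pathwise Weak Order of the Euler Scheme\\ for Degenerate Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Wasserstein distance, for the uniform norm on paths, between a degenerate diffusion with smooth coefficients and its Euler-Maruyama scheme. Let $\sigma_1,\ldots,\sigma_m$ be the diffusion vector fields, and suppose that Lie brackets of length $r\geq2$ are sufficient and necessary to express the fields $(\nabla\sigma_l)\sigma_j$. We show that the order of convergence is $\frac12+\frac{1}{2^{r+1}-4}$, which gives the sequence $\frac34,\frac7{12},\frac{15}{28},\ldots$ The upper bound holds, in particular, under a uniform strong H\"ormander condition. The matching lower bound holds whenever the brackets have locally constant rank at the initial point. Brackets with the drift do not improve the order.
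\end{abstract}

\section{Introduction}

\subsection*{Overview}

Consider the stochastic differential equation (SDE) in $\R^d$
\begin{equation}\label{SDE}
X_t=x_0+\int_0^t b(X_s)\dd s+\sum_{j=1}^m\int_0^t\sigma_j(X_s)\dd W^j_s ,
\end{equation}
where $W$ is a Brownian motion in $\R^m$ and the coefficients are smooth, with bounded derivatives of every positive order. Let $X^n$ be its continuous Euler scheme with $n$ steps on $[0,T]$. We ask how fast
\begin{equation}\label{Wp}
\WW_p(X,X^n):=\inf\ \E\Big(\sup_{0\le t\le T}|Y_t-Y'_t|^p\Big)^{1/p}
\end{equation}
tends to zero, the infimum being taken over all couplings $(Y,Y')$ of the laws of $X$ and $X^n$. By duality, $\WW_1$ is the largest bias that the scheme can produce on a $1$-Lipschitz functional of the trajectory. For this reason its order is called the \textit{pathwise weak order}.

Driving both processes by the same noise gives order $1/2$. Smooth functions of $X_T$ alone are approximated with order $1$ \cite{TT}, and under H\"ormander's condition so are bounded measurable ones \cite{BT}. The problem of locating \eqref{Wp} between these two orders was raised by Alfonsi, Jourdain and Kohatsu-Higa \cite{AJK1}. We address it for degenerate equations, where the answer turns out to depend on the geometry of the noise.

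\subsection*{Related work}

For uniformly elliptic equations in dimension one, \cite{AJK1} proves every order below $2/3$. Cl\'ement and Gloter \cite{CG} obtain the rate $\log n/n$ in dimension one when the diffusion coefficient is linear. For elliptic equations in higher dimension, \cite{AJK2} treats the time marginals. Better rates are also known for \textit{modified} schemes: see \cite{CMT,Davie2} for non-degenerate noise, \cite{Davie1} for a fixed-time bound under a bracket condition of step two, and \cite{FL} for general vector fields. The last two works add a Gaussian substitute for the L\'evy area to the scheme.

For the Euler scheme itself, an example of Davie \cite{Davie2}, worked out in \cite{FL}, shows that the order can be $1/2$ without ellipticity. In that example the solution lies on a circle at each time, so H\"ormander's condition fails. We know of no earlier bound on \eqref{Wp} of order greater than $1/2$ under a bracket condition, even for planar Brownian motion together with its L\'evy area.

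Our starting point is the method used by Sauri \cite{Sauri} for the strong error of delay equations with additive fractional noise. There, both the error and the Malliavin derivative of the solution are written through the resolvent of the linearized equation. The resulting sums with anticipating weights are then split into a Skorokhod integral, bounded by Meyer's inequality, and an explicit trace. We use these two steps to build couplings. The resolvent lets us match the error with a Malliavin derivative in a chosen direction, and the splitting lets us design directions whose traces are prescribed Lie brackets.

Other ingredients also have a history. The leading term of the error goes back to \cite{KP,JP}. Generating brackets by oscillating controls is classical in control theory, see e.g.\ \cite{Liu}, and non-adapted controls are central in \cite{HM}. Integration by parts for weighted quadratic variations is developed in \cite{NNT}. Working through the dyadic scales is in the spirit of \cite{KMT,Davie1,CG}. The passage from short time intervals to $[0,T]$ is Milstein's argument \cite{MT}, which is applied to couplings in \cite{Davie2}.

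\subsection*{Main contributions}

Put $V_{jl}:=(\nabla\sigma_l)\sigma_j$ and
\begin{equation}\label{gamma}
\gamma_r:=\frac12+\frac1{2^{r+1}-4},\qquad r\geq2 .
\end{equation}
We prove the following.
\begin{enumerate}
\item If every $V_{jl}$ is a combination, with coefficients of polynomial growth, of brackets of $\sigma_1,\ldots,\sigma_m$ of length at most $r$, then $\WW_p(X,X^n)\le n^{-\gamma_r+o(1)}$ for all $p\ge1$.
\item If the brackets of length less than $r$ have locally constant ranks at $x_0$ and some $V_{jl}(x_0)$ is outside their span, then $\WW_p(X,X^n)\geq n^{-\gamma_r+o(1)}$ for all $p\geq1$.
\end{enumerate}
Thus the uniform strong H\"ormander condition always gives an order above $1/2$. Each of the orders $\gamma_r$ occurs, and Brownian motion with its L\'evy area has order exactly $3/4$.

\subsection*{Structure of the paper}

Section \ref{sec:prelim} fixes the notation and recalls what we need about Malliavin calculus and resolvents. The theorems and some examples are in Section \ref{sec:main}. All proofs are in Section \ref{sec:proofs}.

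\section{Preliminaries and basic results}\label{sec:prelim}

\subsection{Couplings and brackets}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Repeated indices $j,l$ are summed from $1$ to $m$, and $\mathbf e_j$ denotes a coordinate vector. Couplings are not required to be adapted to any common filtration. We will often \textit{glue}, that is, enlarge a coupling by sampling a further variable from its conditional law given one of the components (see \cite{Villani}, Chapter 1).

The bracket of two vector fields is $[V,V']=(\nabla V')V-(\nabla V)V'$. For a word $I=(j_1,\ldots,j_k)$ with letters in $\{1,\ldots,m\}$ and length $|I|=k\geq 1$, define $\sigma_I$ by
\[
\sigma_{(j)}=\sigma_j,\qquad \sigma_{(I,j)}=[\sigma_j,\sigma_I],
\]
and set
\[
\LL_k(x):=\operatorname{span}\{\sigma_I(x):|I|\le k\}.
\]
The drift does not enter this definition.

\subsection{Elements of Malliavin calculus}

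We follow \cite{Nualart}. Let $\HH=L^2([0,1];\R^m)$ and $W(e)=\int_0^1 e^j_s\dd W^j_s$ for $e\in\HH$. Let $D$ be the Malliavin derivative, $\delta$ its adjoint, and $\|\cdot\|_{k,p}$ the Sobolev norms. For a random element $u$ of $\HH$ put $D_uF=\langle DF,u\rangle_\HH$. When all the Sobolev norms of $F$ and $u$ are finite,
\begin{equation}\label{ibp}
\E(F\delta(u))=\E(D_uF),\qquad F\delta(u)=\delta(Fu)+D_uF .
\end{equation}
If $F$ is a vector, these operations act on each coordinate. If $u=(u^I)$ is a finite family, $\delta(u)$ is the vector $(\delta(u^I))$ and $D_uF$ is the matrix with columns $D_{u^I}F$.

We will start \eqref{SDE} from a variable point $x$. For a Hilbert-valued random variable $F$ and a number $a>0$, we write $F=\OO(a)$ if for all $k,p$ there is $C$ such that
\[
\|F\|_{k,p}\le C(1+|x|)^Ca .
\]
Here $C$ must not depend on $x$ or $n$, nor on the times, scales and interpolation parameters on which $F$ and $a$ depend. The following rules will be used throughout.
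\begin{enumerate}
\item If $F=\OO(a)$ and $F'=\OO(a')$, their products and inner products are $\OO(aa')$.
\item If $F=\OO(a)$, then $DF=\OO(a)$. If $u=\OO(a)$ in $\HH$, then $\delta(u)=\OO(a)$, by Meyer's inequality (\cite{Nualart}, Proposition 1.5.7).
\item If $f_s=\OO(a)$ for $s$ in an interval $Q$ of length $|Q|$, then $\int_Qf_s\dd s=\OO(a|Q|)$ and $f\mathbf 1_Q=\OO(a|Q|^{1/2})$ in $\HH$, by Minkowski's inequality. Hence, for adapted $f$, also $\int_Qf^j_s\dd W^j_s=\OO(a|Q|^{1/2})$.
\item If $F=\OO(1)$ and $\varphi$ is smooth with all derivatives of polynomial growth, then $\varphi(F)=\OO(1)$.
\end{enumerate}
It is standard that the solution of \eqref{SDE} and its Euler scheme are $\OO(1)$ at times $t\le1$; see \cite{Nualart}, Section 2.2, and \cite{BT}. The same is true of the fundamental matrix, and of its inverse, of a linear SDE whose coefficients are adapted, bounded and $\OO(1)$. In each case one differentiates the equation and applies the Burkholder-Davis-Gundy and Gronwall inequalities.

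\subsection{The resolvent of the linearized equation}

Let $J$ solve $\dd J_t=\nabla b(X_t)J_t\dd t+\nabla\sigma_j(X_t)J_t\dd W^j_t$ with $J_0=\Id$, and put $Z^I_t:=J_t^{-1}\sigma_I(X_t)$. Then (\cite{Nualart}, Section 2.3) for any random $w\in\HH$, adapted or not,
\begin{equation}\label{DX}
D_wX_t=J_t\int_0^tZ^{(j)}_sw^j_s\dd s ,
\end{equation}
and It\^o's formula gives
\begin{equation}\label{dZ}
\dd Z^I_t=Z^{(I,l)}_t\dd W^l_t+\zeta^I_t\dd t,\qquad Z^I_t,\ \zeta^I_t=\OO(1).
\end{equation}
In particular $J_t=\Id+\OO(\sqrt t)$ and $Z^I_t=\sigma_I(x)+\OO(\sqrt t)$.

\section{The Euler-Maruyama method}\label{sec:main}

Let $h=T/n$ and $\TT(s)=\lfloor s/h\rfloor h$. The scheme is defined for $t\geq0$ by
\begin{equation}\label{Euler}
X^n_t=x_0+\int_0^tb(X^n_{\TT(s)})\dd s+\int_0^t\sigma_j(X^n_{\TT(s)})\dd W^j_s .
\end{equation}
Recall that $b$ and $\sigma_j$ are always assumed to be smooth with bounded derivatives of every positive order. The local error of the scheme points in the directions $V_{jl}=(\nabla\sigma_l)\sigma_j$. Our hypothesis says that brackets of length at most $r$ reach these directions.

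\medskip\noindent\textbf{Condition} $(\mathrm H_r)$. There is $C>0$ such that, for all $x\in\R^d$ and all $j,l$,
\[
V_{jl}(x)=\sum_{|I|\le r}a^I_{jl}(x)\sigma_I(x)\qquad\text{for some numbers with}\quad|a^I_{jl}(x)|\le C(1+|x|)^C .
\]
No regularity of $a^I_{jl}$ in $x$ is required.

\begin{theorem}[The upper bound]\label{thm:upper}
Let $r\geq2$ and assume $(\mathrm H_r)$. For every $x_0\in\R^d$, $T>0$, $p\geq1$ and $\alpha>0$ there is $C>0$ such that, for all $n$,
\[
\WW_p(X,X^n)\le Cn^{-\gamma_r+\alpha}.
\]
\end{theorem}

\begin{remark}
Condition $(\mathrm H_r)$ follows from the uniform strong H\"ormander condition
\begin{equation}\label{Hor}
\sum_{|I|\le r}\langle\sigma_I(x),v\rangle^2\geq c(1+|x|)^{-C}|v|^2,\qquad x,v\in\R^d,
\end{equation}
by taking the coefficients of least Euclidean norm. It may also hold when \eqref{Hor} fails, or with a smaller $r$.
\end{remark}

The exponent cannot be improved. The next result shows this for individual equations, not just for a worst case.

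\begin{theorem}[The lower bound]\label{thm:lower}
Let $r\geq2$. Assume that $\dim\LL_k$ is constant near $x_0$ for each $k\le r-1$, and that $V_{jl}(x_0)\notin\LL_{r-1}(x_0)$ for some $j,l$. Then, for every $\alpha>0$ and every sequence of couplings $(Y^n,Y'^n)$ of $X$ and $X^n$,
\[
\PP\Big(\sup_{0\le t\le T}|Y^n_t-Y'^n_t|\le n^{-\gamma_r-\alpha}\Big)\longrightarrow0 .
\]
In particular, $\WW_1(X,X^n)\geq\frac12n^{-\gamma_r-\alpha}$ for all large $n$.
\end{theorem}

Since $\gamma_r\downarrow1/2$ and the strong order is at least $1/2$, the two theorems give the following.

\begin{corollary}[The exact order]\label{cor}
Let $p\geq1$ and suppose that each $\LL_k$ has constant dimension near $x_0$.
\begin{enumerate}
\item If $r\geq2$, $(\mathrm H_r)$ holds and some $V_{jl}(x_0)\notin\LL_{r-1}(x_0)$, then $\WW_p(X,X^n)=n^{-\gamma_r+o(1)}$.
\item If some $V_{jl}(x_0)$ belongs to no $\LL_k(x_0)$, then $\WW_p(X,X^n)=n^{-1/2+o(1)}$.
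\end{enumerate}
\end{corollary}

\begin{remark}
Here are three applications.
\begin{enumerate}
\item Suppose that \eqref{Hor} holds with $r=2$ and that $\dim\LL_1$ is constant and less than $d$ near $x_0$. As $[\sigma_j,\sigma_l]=V_{jl}-V_{lj}$, some $V_{jl}(x_0)$ is outside $\LL_1(x_0)$. So the order is $3/4$, whatever the drift. This covers $\sigma_1=(1,0,-x^2/2)$, $\sigma_2=(0,1,x^1/2)$, that is, Brownian motion with its L\'evy area.
\item On $\R^{r+1}$, with coordinates $x^0,\ldots,x^r$, take
\[
\sigma_1=\mathbf e_0+\sum_{k=2}^rx^{k-1}\mathbf e_k,\qquad\sigma_2=\mathbf e_1+x^1\mathbf e_r .
\]
For $2\le k\le r$ the non-zero brackets of length $k$ are $\pm\mathbf e_k$. All the $V_{jl}$ lie in the span of $\mathbf e_2,\ldots,\mathbf e_r$, and $V_{22}=\mathbf e_r\notin\LL_{r-1}$. Hence the order is $\gamma_r$ from every initial point.
\item On $\R^2$ take $m=1$, $\sigma_1=(1,x^1)$ and $b=(0,x^1)$. One bracket with the drift suffices for the parabolic H\"ormander condition. However, $\LL_k=\R\sigma_1$ for all $k$ and $V_{11}=(0,1)$, so the order is $1/2$.
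\end{enumerate}
\end{remark}

\begin{remark}
The following heuristic explains \eqref{gamma}. Over a time $\ell$ the error has size $\sqrt{h\ell}$. We want to move $X_\ell$ along a bracket of length $r$ without moving the rest of the path by more than the endpoint. This calls for nested oscillations of the noise at the scales $\ell^2,\ell^4,\ldots,\ell^{2^{r-1}}$, and a unit displacement then costs $\ell^{1/2-2^{r-1}}$ in $\HH$. The error can be hidden in the noise as long as its cost is at most one, that is, if $h\le\ell^{2^r-2}$. At equality, $\sqrt{h\ell}=h^{\gamma_r}$.
\end{remark}

\begin{remark}
We do not identify the factors $n^{o(1)}$, and Theorem \ref{thm:lower} leaves out initial points at which the ranks jump. Nor do we determine the order under $(\mathrm H_1)$, which includes elliptic equations. There Theorem \ref{thm:upper} applies with $r=2$, but we make no claim of sharpness.
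\end{remark}

\section{Proofs}\label{sec:proofs}

The letter $C$ stands for a constant that does not depend on $n$ and may vary between occurrences. We write $a\lesssim a'$ if $a\le Ca'$, and $a\asymp a'$ if also $a'\lesssim a$. It is enough to consider large $n$. In Subsections \ref{sub:error}--\ref{sub:block}, both $X$ and $X^n$ start from an arbitrary point $x$ and are observed on a short interval $[0,\ell]$, with $h\le\ell\le1$. We set
\[
U:=X-X^n,\qquad\eps:=\sqrt{h\ell}.
\]

\subsection{Exact representation of the error and a basic decomposition}\label{sub:error}

\begin{lemma}\label{lem:error}
Let $M^{jl}_t=\int_0^t(W^j_s-W^j_{\TT(s)})\dd W^l_s$. For $t\le\ell$, both $M^{jl}_t$ and $U_t$ are $\OO(\eps)$, and
\[
U_t=V_{jl}(x)M^{jl}_t+\OO(\eps\sqrt\ell),\qquad\E(U_\ell)=\OO(\eps\ell).
\]
\end{lemma}

\begin{proof}
The bound on $M^{jl}$ is immediate. Put
\[
S^j_t=\int_0^1\nabla\sigma_j(X^n_t+yU_t)\dd y,\qquad N^j_t=\sigma_j(X^n_t)-\sigma_j(X^n_{\TT(t)}),
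\]
and define $S^0,N^0$ in the same way from $b$. Then
\begin{equation}\label{linU}
\dd U_t=(S^0_tU_t+N^0_t)\dd t+(S^j_tU_t+N^j_t)\dd W^j_t .
\end{equation}
If $R$ is the resolvent (fundamental matrix) of the homogeneous equation, then
\[
U_t=R_t\int_0^tR_s^{-1}\big[(N^0_s-S^j_sN^j_s)\dd s+N^j_s\dd W^j_s\big].
\]
The matrices $S^0,\ldots,S^m$ are bounded and $\OO(1)$, so $R_t^{\pm1}=\OO(1)$. Also $N^0_s,\ldots,N^m_s=\OO(\sqrt h)$. Therefore $U_t=\OO(\eps)$, and \eqref{linU} then gives $U_t=\int_0^tN^l_s\dd W^l_s+\OO(\eps\sqrt\ell)$. Since $X^n_s-x=\OO(\sqrt\ell)$, Taylor's formula yields
\[
N^l_s=V_{jl}(x)(W^j_s-W^j_{\TT(s)})+\OO(\eps),
\]
and the expansion follows. Finally, $\E(N^0_s)=\OO(h)$ by It\^o's formula, and $h\le\eps$. Taking expectations in \eqref{linU} proves the last claim.
\end{proof}

\subsection{Moving the endpoint along a bracket}

The next proposition is the core of the upper bound. Its parameter $\kappa$ trades the norm of a direction against the displacement that it causes inside the interval.

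\begin{proposition}\label{prop:control}
Let $r\geq2$, $|I|\le r$ and $\sqrt\ell\le\kappa\le1$. There is a random $w\in\HH$ such that, for $t\le\ell$,
\[
w=\OO\big(\kappa\,\ell^{1/2-2^{r-1}}\big),\qquad D_wX_t=\OO(1/\kappa),\qquad D_wX_\ell=\sigma_I(x)+\OO(\sqrt\ell/\kappa).
\]
\end{proposition}

\begin{proof}
Write $I=(j_1,\ldots,j_k)$ and $I_a=(j_1,\ldots,j_a)$. If $k=1$, take $w=\ell^{-1}\mathbf 1_{[0,\ell]}\mathbf e_{j_1}$ and use \eqref{DX}. Assume from now on that $k\geq2$.

\textbf{Construction.} Let $\kappa_1=\kappa$ and $\kappa_a=1$ for $a\geq2$. Put $s_k=\ell$ and, for $a=k-1,\ldots,1$, choose $s_a\in\{\ell2^{-i}:i\geq1\}$ with
\begin{equation}\label{scales}
\frac{s_{a+1}^2}{4\kappa_a^2}<s_a\le\frac{s_{a+1}^2}{2\kappa_a^2}.
\end{equation}
Since $\kappa_a^2\geq\ell\geq s_{a+1}$, we have $s_a\le s_{a+1}/2$. Let $\mathcal Q_a$ be the partition of $[0,\ell)$ into intervals of length $s_a$.

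For an interval $Q$, let $t_Q$ be its left endpoint. Let $g_Q$ equal $-1$ on its left half, $1$ on its right half and $0$ elsewhere. The function
\[
f_Q(t)=\sqrt{12}\,|Q|^{-3/2}\int_t^\infty g_Q(y)\dd y
\]
is supported in $Q$, has norm one in $L^2$, and is bounded by $(3/|Q|)^{1/2}$. Set $\xi^l_Q=W(f_Q\mathbf e_l)$ and, on $[0,\ell)$,
\[
\psi^a=\sqrt{12/s_a}\sum_{Q\in\mathcal Q_a}\xi_Q^{j_{a+1}}g_Q,\qquad
\Phi^a=\frac1\ell\prod_{i=a}^{k-1}\psi^i,\qquad w=\Phi^1\mathbf e_{j_1},
\]
with $\Phi^k=1/\ell$. By \eqref{scales} and descending induction, $\Phi^a_t=\OO(1/s_a)$ for $a\geq2$, and $\Phi^1_t=\OO(\kappa/s_2^2)$. As $s_2^2\asymp\ell^{2^{k-1}}$, the bound on $w$ follows.

\textbf{Each factor creates one bracket.} Put $\mathcal I_a(t)=\int_0^t\Phi^a_yZ^{I_a}_y\dd y$. We claim that for $1\le a<k$
\begin{equation}\label{claim}
\mathcal I_a(t)-\mathcal I_{a+1}(t)=\OO(1/\kappa_a),\qquad\mathcal I_a(\ell)-\mathcal I_{a+1}(\ell)=\OO(\sqrt\ell/\kappa_a).
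\end{equation}
Write $s=s_a$, $s'=s_{a+1}$ and $j'=j_{a+1}$, so that $\sqrt s/s'\asymp1/\kappa_a$. For $Q\in\mathcal Q_a$, an integration by parts in time and \eqref{dZ} give
\[
\int_Qg_Q(y)Z^{I_a}_y\dd y=\frac{s^{3/2}}{\sqrt{12}}\int_Qf_Q\,\dd Z^{I_a}
=\frac{s^{3/2}}{\sqrt{12}}Z^{(I_a,l)}_{t_Q}\xi^l_Q+\OO(s^2).
\]
Consequently,
\begin{equation}\label{resonance}
\int_Q\big(\psi^a_yZ^{I_a}_y-Z^{I_{a+1}}_y\big)\dd y
=s\,Z^{(I_a,l)}_{t_Q}\big(\xi^l_Q\xi^{j'}_Q-\mathbf 1_{l=j'}\big)+\OO(s^{3/2}).
\end{equation}
On $Q$ the process $\Phi^{a+1}$ has a constant value $\Phi_Q=\OO(1/s')$. This value is a deterministic number of order $1/s'$ times a product of at most $r$ variables $\xi^{i}_{Q'}$ with $|Q'|\geq s'$. For each of them $|\langle f_{Q'},f_Q\rangle|\le(3s/s')^{1/2}$. Moreover, $Z^{(I_a,l)}_{t_Q}$ has zero derivative in directions supported in $Q$. Hence $F_Q=\Phi_QZ^{(I_a,l)}_{t_Q}$ satisfies
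\[
F_Q=\OO(1/s'),\qquad D_{f_Q\mathbf e_{j'}}D_{f_Q\mathbf e_l}F_Q=\OO(s/s'^2).
\]
Multiply \eqref{resonance} by $\Phi_Q$ and sum over the intervals $Q\subseteq[0,t]$. By Lemma \ref{lem:quad} below, the result is
\[
\OO\Big(\frac{\sqrt{s\ell}}{s'}+\frac{\ell s}{s'^2}+\frac{\ell\sqrt s}{s'}\Big)
=\OO\Big(\frac{\sqrt\ell}{\kappa_a}+\frac{\ell}{\kappa_a^2}\Big)=\OO(\sqrt\ell/\kappa_a).
\]
There remains at most one incomplete interval, and none if $t=\ell$. It contributes $\OO(\sqrt s/s')=\OO(1/\kappa_a)$. This proves \eqref{claim}.

To finish, note that $D_wX_t=J_t\mathcal I_1(t)$, that $J_t=\Id+\OO(\sqrt\ell)$, and that $\mathcal I_k(t)=(t/\ell)\sigma_I(x)+\OO(\sqrt\ell)$.
\end{proof}

\subsection{A coupling on one block}\label{sub:block}

Assume $(\mathrm H_r)$ with $r\ge2$, and fix $\eta\in(0,1/4)$. Let $\ell$ be the smallest number of the form $2^Lh$, $L\in\mathbb N$, such that $\ell^{2^r-2}\geq h^{1-2\eta}$. Then $\ell\to0$ and
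\begin{equation}\label{ell}
\ell\geq\sqrt h,\qquad\ell^{1/2-2^{r-1}}\le h^\eta/\eps,\qquad\eps\lesssim h^{\gamma_r-\eta}.
\end{equation}
With the same noise, $X$ and $X^n$ are at distance $\eps$ on $[0,\ell]$. We now keep essentially this distance and gain a factor $\sqrt\ell$ at the endpoint.

\begin{proposition}\label{prop:block}
Let $p\geq2$ and $\bar\eps=n^{2/p}\eps\log^2n$. For every $x$ there is a coupling $(Y,Y')$ of $X$ and $X^n$ on $[0,\ell]$ such that
\begin{equation}\label{cost}
\E\Big(\sup_{t\le\ell}|Y_t-Y'_t|^p+\ell^{-p/2}|Y_\ell-Y'_\ell|^p\Big)\le C(1+|x|)^C\bar\eps^{\,p},
\end{equation}
where $C$ does not depend on $x$ or $n$.
\end{proposition}

\begin{proof}
Let $A$ be the matrix with columns $\sigma_I(x)$, $|I|\le r$, and put $G^I=a^I_{jl}(x)M^{jl}_\ell$. By Lemma \ref{lem:error},
\begin{equation}\label{UG}
U_\ell=AG+\OO(\eps\sqrt\ell),\qquad G=\OO(\eps).
\end{equation}
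For $\theta\in[0,1]$ set $X^\theta=X-\theta U$. Call a process $\Xi$ \textit{null} if, for every finite set $\mathbb T\subset[0,\ell]$ and every smooth compactly supported function $F$ on $(\R^d)^{\mathbb T}$,
\[
\sum_{t\in\mathbb T}\E\big(\nabla_tF(X^\theta)\cdot\Xi_t\big)=0 ,
\]
where $\nabla_t$ is the gradient in the variable indexed by $t$. Adding a null process to the velocity $-U$ does not affect the evolution of the law of $X^\theta$. We will construct a null process $\Xi^\theta$, polynomial in $\theta$, with
\begin{equation}\label{goal}
U_t-\Xi^\theta_t=\OO(\eps\log^2n),\qquad U_\ell-\Xi^\theta_\ell=\OO(\eps\sqrt\ell\log^2n).
\end{equation}

\textbf{Step 1: Directions for $X^\theta$.} Let $\kappa\in[\sqrt\ell,1]$ and let $w=(w^I)_{|I|\le r}$ be given by Proposition \ref{prop:control}. By \eqref{ell}, $w=\OO(h^\eta\kappa/\eps)$. Thus $D_wU_t$ and $D_wG$ are $\OO(h^\eta)$, and \eqref{UG} gives
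\[
D_wX^\theta_\ell=A(\Id-\theta D_wG)+\OO(\sqrt\ell/\kappa).
\]
Let $P=\sum_{0\le i<1/\eta}(\theta D_wG)^i$. Then $P=\OO(1)$ and $(\Id-\theta D_wG)P=\Id+\OO(h)$. The family $w_\kappa^I=\sum_{I'}w^{I'}P^{I'I}$ satisfies $D_{w_\kappa}X^\theta_t=(D_wX^\theta_t)P$, and hence
\begin{equation}\label{wk}
w_\kappa=\OO(\kappa/\eps),\qquad D_{w_\kappa}X^\theta_t=\OO(1/\kappa),\qquad D_{w_\kappa}X^\theta_\ell=A+\OO(\sqrt\ell/\kappa).
\end{equation}

\textbf{Step 2: Exchanging two directions.} For two families $u,w$ define
\[
\Xi_t(u,w)=\sum_{|I|\le r}\delta\big((D_{w^I}X^\theta_t)\,u^I-(D_{u^I}X^\theta_t)\,w^I\big).
\]
This process is null. Indeed, by \eqref{ibp},
\[
\sum_{t\in\mathbb T}\E\Big(\nabla_tF(X^\theta)\cdot\delta\big((D_{w^I}X^\theta_t)u^I\big)\Big)
=\sum_{s,t\in\mathbb T}\E\Big(\nabla_s\nabla_tF(X^\theta)\big[D_{u^I}X^\theta_s,D_{w^I}X^\theta_t\big]\Big),
\]
and the right-hand side is symmetric in $u$ and $w$.

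Say that $u$ has \textit{level} $\kappa\in[\sqrt\ell,1]$, with a random square matrix $\Gamma=\OO(\eps^2)$, if
\begin{equation}\label{level}
u=\OO(\kappa\eps),\qquad D_uX^\theta_t=\OO(\eps^2/\kappa),\qquad D_uX^\theta_\ell=A\Gamma+\OO(\eps^2\sqrt\ell/\kappa).
\end{equation}
For such a $u$, put $\kappa'=\max\{\kappa/2,\sqrt\ell\}$ and $u'^{I}=\sum_{I'}\Gamma^{II'}w_{\kappa'}^{I'}$. From \eqref{wk}, \eqref{level} and Meyer's inequality,
\begin{equation}\label{exchange}
\Xi_t(u,w_{\kappa'})=\OO(\eps),\qquad\Xi_\ell(u,w_{\kappa'})=A\delta(u)-A\delta(u')+\OO(\eps\sqrt\ell).
\end{equation}
Furthermore, $D_{u'}X^\theta_t=(D_{w_{\kappa'}}X^\theta_t)\Gamma^\top$. So $u'$ has level $\kappa'$, with matrix $\Gamma^\top$.

Repeat this operation until the level is $\sqrt\ell$, which takes at most $C\log n$ steps. The constants do not grow along the way, because each new family is $\Gamma$ or $\Gamma^\top$ times one of the families \eqref{wk}. The divergence of the last family is $\OO(\eps\sqrt\ell)$. Adding up the relations \eqref{exchange}, we obtain for every $u$ satisfying \eqref{level} a null process $\Xi[u]$ with
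\begin{equation}\label{cascade}
\Xi_t[u]=\OO(\eps\log n),\qquad\Xi_\ell[u]=A\delta(u)+\OO(\eps\sqrt\ell\log n).
\end{equation}

\textbf{Step 3: Splitting the error into levels.} We have $G=\delta(u)$, where
\[
u^I_s=a^I_{jl}(x)(W^j_s-W^j_{\TT(s)})\mathbf e_l,\qquad s<\ell .
\]
Let $k_*$ be the largest integer with $2^{k_*}\le1/\ell$. By \eqref{ell}, $2^{k_*}h\le\ell$. For $0\le k\le k_*$, let $\mathsf P_k$ be the operator that averages in time over the partition of $[0,\ell)$ into intervals of length $2^kh$. Then
\[
u=\sum_{k=0}^{k_*}u_k+\mathsf P_{k_*}u,\qquad u_0=u-\mathsf P_0u,\qquad u_k=\mathsf P_{k-1}u-\mathsf P_ku\quad(k\geq1).
\]
If the endpoints of $Q$ are multiples of $h$, then
\[
\int_Q(W_s-W_{\TT(s)})\dd s=\int_Q(\TT(s)+h-s)\dd W_s=\OO(h|Q|^{1/2}).
\]
Therefore $(\mathsf P_ku)_s$ and $(u_k)_s$ are $\OO(2^{-k/2}\sqrt h)$. In particular $\delta(\mathsf P_{k_*}u)=\OO(\eps\sqrt\ell)$.

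We check that $u_k$ has level $\kappa=2^{-k/2}$. The bound $u_k=\OO(\kappa\eps)$ is clear. Let $v=u_k^I$, and let $Q$ be one of the intervals of length $2^kh=h/\kappa^2$. Then $\int_Qv_s\dd s=0$, and for $s\in Q$ relation \eqref{dZ} gives
\[
Z^{(j)}_s-Z^{(j)}_{t_Q}=\sigma_{(j,l)}(x)(W^l_s-W^l_{t_Q})+\OO(|Q|^{1/2}\sqrt\ell).
\]
Hence
\[
\int_QZ^{(j)}_sv^j_s\dd s=\sigma_{(j,l)}(x)\int_Q(W^l_s-W^l_{t_Q})v^j_s\dd s+\OO(h\sqrt\ell\,|Q|),
\]
where the integral on the right is $\OO(h|Q|)$. An incomplete interval contributes $\OO(h^{3/2}/\kappa)$, which is $\OO(\eps^2/\kappa)$ because $\sqrt h\le\ell$. Since $r\geq2$, the vectors $\sigma_{(j,l)}(x)$ are columns of $A$. Summing over $Q$ in \eqref{DX} thus gives the last two properties in \eqref{level} for $\theta=0$. They persist for all $\theta$, since $D_{u_k}U_t$ and $D_{u_k}G$ are $\OO(\eps^2)$ and, by \eqref{UG},
\[
D_{u_k}U_\ell=AD_{u_k}G+\OO(\eps^2\sqrt\ell).
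\]
Now \eqref{UG} and \eqref{cascade} show that $\Xi^\theta=\sum_{k\le k_*}\Xi[u_k]$ satisfies \eqref{goal}.

\textbf{Step 4: The coupling.} Let $\mathbb T$ consist of the multiples of $h/n$ in $[0,\ell]$. It contains $\ell$ and has at most $n^2$ points. Lemma \ref{lem:transport} below and \eqref{goal} give a coupling of the restrictions of $X$ and $X^n$ to $\mathbb T$ such that
\[
\max_{t\in\mathbb T}\|Y_t-Y'_t\|_p+\ell^{-1/2}\|Y_\ell-Y'_\ell\|_p\le C(1+|x|)^C\eps\log^2n .
\]
Extend it to the whole paths by gluing. Between consecutive points of $\mathbb T$, the oscillation of either path has $L^p$ norm at most $C(1+|x|)\sqrt{h/n}\le C(1+|x|)\eps$. Bounding the $p$th power of a maximum by the sum of the $p$th powers yields \eqref{cost}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Keep $\ell$, $p$ and $\bar\eps$ as in Proposition \ref{prop:block}. The cost in \eqref{cost} is continuous, so optimal couplings for it can be chosen measurably in $x$ (\cite{Villani}, Corollary 5.22). By gluing we adjoin a Brownian motion that drives $Y$. This gives a probability kernel $\pi_x$ for triples $(W,Y,Y')$ on $[0,\ell]$.

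We build a process $X'$ block by block, starting from $x_0$. Let $\mathcal G_k$ be generated by the first $k$ blocks. Given $\mathcal G_k$, draw $(W^{(k)},Y^{(k)},Y'^{(k)})$ from $\pi_{x}$ with $x=X'_{k\ell}$, and set $X'_{k\ell+t}=Y'^{(k)}_t$ for $t\le\ell$. Since $\ell$ is a multiple of $h$, $X'$ has the law of the Euler scheme. Each $W^{(k)}$ is a Brownian motion independent of $\mathcal G_k$, so their concatenation is a Brownian motion. Let $X$ be the solution of \eqref{SDE} driven by it.

For $k\le\lceil T/\ell\rceil$ put $e_k=X_{k\ell}-X'_{k\ell}$, and write
\[
e_{k+1}=e_k+c_k+c'_k,\qquad c_k=X_{(k+1)\ell}-Y^{(k)}_\ell-e_k,\qquad c'_k=Y^{(k)}_\ell-Y'^{(k)}_\ell .
\]
The processes $X_{k\ell+\cdot}$ and $Y^{(k)}$ solve the same Lipschitz SDE with the same noise, from points that differ by $e_k$. Therefore
\[
\Big\|\sup_{t\le\ell}|X_{k\ell+t}-Y^{(k)}_t|\Big\|_p\lesssim\|e_k\|_p,\qquad
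\|c_k\|_p\lesssim\sqrt\ell\|e_k\|_p,\qquad\|\E(c_k|\mathcal G_k)\|_p\lesssim\ell\|e_k\|_p .
\]
The Euler scheme has bounded moments of all orders, so \eqref{cost} gives $\|c'_k\|_p\lesssim\bar\eps\sqrt\ell$. The conditional mean of $c'_k$ depends only on the marginals of the coupling. Thus Lemma \ref{lem:error} gives $\|\E(c'_k|\mathcal G_k)\|_p\lesssim\eps\ell$. Applying Burkholder's inequality to the centered increments of $e_k$, we get
\[
\|e_k\|_p^2\lesssim\bar\eps^{\,2}+\ell\sum_{i<k}\|e_i\|_p^2 .
\]
By Gronwall's inequality, $\|e_k\|_p\lesssim\bar\eps$. Together with \eqref{cost}, this bounds the $L^p$ norm of the supremum of $|X-X'|$ on each block by $C\bar\eps$. There are at most $n$ blocks, so by \eqref{ell}
\[
\WW_p(X,X^n)\lesssim n^{1/p}\bar\eps\lesssim n^{-\gamma_r+\eta+3/p}\log^2n .
\]
As $\WW_p$ increases with $p$, it remains to take $\eta$ small and $p$ large.
\end{proof}

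\subsection{Proof of Theorem \ref{thm:lower}}

We will show that two copies of the diffusion which stay within distance $\eps$ on $[0,\ell]$ must be much closer at time $\ell$ in the directions orthogonal to $\LL_{r-1}(x_0)$. The Euler scheme does not have this property, so it cannot be close to any copy.

Since the coupling is arbitrary, we need estimates that can be used path by path. Let $F$ be a random quantity that depends on $n$, and possibly on an index taking polynomially many values. We write $F\prec a$, or $F=O_\prec(a)$, if for all $c,c'>0$ and all large $n$ the inequality $|F|\le n^{c}a$ holds for all values of the index outside an event of probability at most $n^{-c'}$. This is the case if $\|F\|_p\le C_pa$ for every $p$. If $\chi_i$ are martingale differences with $\|\chi_i\|_p\le C_pa$ for every $p$, and $F_i\prec a'$ are predictable weights, then
\begin{equation}\label{mart}
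\sum_{i_1\le i<i_2}F_i\chi_i\prec aa'\sqrt{i_2-i_1}.
\end{equation}
To see this, truncate $F_i$ at $n^ca'$ and apply Burkholder's inequality.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\textbf{Step 1: Scales and reductions.} Fix $0<\eta<\min\{2^{-r},\alpha/2\}$. Choose integer powers $\lambda,\tau$ of $2$ with $\lambda\asymp h^\eta$ and $\tau^{2^{r-1}-1}\asymp\lambda\sqrt h$. Set
\[
\ell=\lambda\tau,\qquad s_k=\tau^{2^{r-k}},\quad\rho_k=s_k/\tau\quad(1\le k\le r),\qquad s=s_1,\qquad N=\ell/s,
\]
and, as before, $\eps=\sqrt{h\ell}$. For large $n$ we have $\tau\le\lambda$, so $s_{r-1}\le\ell$ and $\sqrt\ell\le\lambda$. Also $\ell/h\to\infty$. Direct computation gives
\begin{equation}\label{rel}
\begin{gathered}
\rho_r=1,\qquad\rho_{k+1}\sqrt{s_k}=\rho_k\geq s_k,\qquad\rho_k\ell/s_k=\lambda,\qquad\rho_1\sqrt\ell\asymp\lambda\eps,\\
\eps\asymp s/\sqrt\ell,\qquad s\lesssim\eps\lesssim\sqrt s\le\rho_2,\qquad\lambda\eps\gtrsim h^{\gamma_r+2\eta}.
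\end{gathered}
\end{equation}
By the last relation, it suffices to show that the probability that the coupled paths stay within distance $\lambda\eps$ on $[0,\ell]$ tends to zero.

Up to the exit from a neighborhood of $x_0$, the laws of $X$ and $X^n$ depend only on the values of $b$ and $\sigma\sigma^\top$ there, where $\sigma=(\sigma_1,\ldots,\sigma_m)$. The probability of an exit before time $\ell$ tends to zero. So a modification of the coefficients that preserves $b$ and $\sigma\sigma^\top$ near $x_0$ changes both laws on $[0,\ell]$ by $o(1)$ in total variation, and does not affect our claim. As $\sigma$ has constant rank near $x_0$, there is a smooth matrix $O(x)$ whose columns are an orthonormal basis of $(\ker\sigma(x))^\perp$. The columns of $\sigma$ and of $\sigma O$ are smooth combinations of each other. Hence replacing $\sigma$ by $\sigma O$ preserves $\sigma\sigma^\top$, the spaces $\LL_k$, and the span of the $V_{jl}$ modulo $\LL_1$. We may therefore assume that the coefficients are bounded and that $\sigma_1(x_0),\ldots,\sigma_m(x_0)$ are linearly independent.

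By gluing, we realize the coupled paths as the solution $\tilde X$ driven by a Brownian motion $\tilde W$, and the scheme $X^n$ driven by a Brownian motion $W$. Nothing is assumed about the joint law of $W$ and $\tilde W$. Let $X$ be the solution driven by $W$, and put
\[
\Omega_n=\Big\{\sup_{t\le\ell}|\tilde X_t-X^n_t|\le\lambda\eps\Big\}.
\]
Choose a row vector $\nu$ that annihilates $\LL_{r-1}(x_0)$ but not all the $V_{jl}(x_0)$. By Lemma \ref{lem:error} and the central limit theorem for the increments of $M^{jl}$ over the Euler steps, which are i.i.d.,
\begin{equation}\label{clt}
\nu U_\ell/\eps\overset{d}{\longrightarrow}\mathcal N\Big(0,\tfrac12\sum_{j,l}(\nu V_{jl}(x_0))^2\Big),
\end{equation}
and the variance is positive. We will prove that
\begin{equation}\label{rigid}
\mathbf 1_{\Omega_n}\,\nu(\tilde X_\ell-X_\ell)\prec\lambda\eps .
\end{equation}
This implies $\mathbf 1_{\Omega_n}\nu U_\ell\prec\lambda\eps$. Hence $\PP(\Omega_n)\le\PP(|\nu U_\ell|\le\sqrt\lambda\,\eps)+o(1)$, which tends to zero by \eqref{clt}.

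\textbf{Step 2: A slowly varying covector.} For the rest of the proof, $t_i=is$ for $0\le i\le N$, and we abbreviate $X_i=X_{t_i}$ and $\beta_i=W_{t_{i+1}}-W_{t_i}$. A superscript $+$ denotes the Moore-Penrose inverse, which is smooth along matrices of constant rank. Functions that are defined only locally are extended smoothly with compact support.

For $x$ near $x_0$ and $v\in\R^d$ let $\mathsf M(x)[v]=(\sigma(x)^+v)^j\,\nabla\sigma_j(x)$. We define a discrete version of the inverse resolvent by
\[
K_0=\Id,\qquad K_{i+1}=K_i(\Id-\mathsf m_i),\qquad\mathsf m_i=\mathsf M(X_i)[X_{i+1}-X_i].
\]
Given the past of $W$, the matrix $\mathsf m_i$ has mean $O(s)$ and $L^p$ norms $O(\sqrt s)$. By the inequalities of Burkholder and Gronwall, $z_i=(X_i,K_i)$ satisfies
\begin{equation}\label{zinc}
z_i-z_{i'}\prec|t_i-t_{i'}|^{1/2}.
\end{equation}
In particular, all the $z_i$ lie in any fixed neighborhood of $z_0=(x_0,\Id)$, outside an event that is negligible for $\prec$. The identities below are understood outside this event. We have $\mathsf m_i=\beta^j_i\nabla\sigma_j(X_i)+O_\prec(s)$, so Taylor's formula gives
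\begin{equation}\label{dZdisc}
K_{i+1}\sigma_I(X_{i+1})-K_i\sigma_I(X_i)=K_i\sigma_{(I,j)}(X_i)\beta^j_i+O_\prec(s).
\end{equation}

For $z=(x,K)$, let $\ZZ_k(z)$ be the matrix with columns $K\sigma_I(x)$, $|I|\le k$. If $k\le r-1$, it has constant rank near $z_0$. Let $[i]_k$ be the largest $i'\le i$ such that $t_{i'}$ is a multiple of $s_k$; note that $[i]_1=i$. Define adapted row vectors by
\[
\mu^r_i=\nu,\qquad\mu^k_i=\mu^{k+1}_i\big(\Id-\ZZ_k\ZZ_k^+\big)(z_{[i]_k})\quad(k=r-1,\ldots,1),
\]
and put $\mu_i=\mu^1_i$ and $q_i=\mu_iK_i$. Then $\mu_0=\nu$. For $k<r$, we have $\mu^k_i=\mu^k_{[i]_k}$, and this vector annihilates $\ZZ_k(z_{[i]_k})$. We claim that
\begin{equation}\label{cert}
q_i\sigma_j(X_i)=0,\qquad q_i[\sigma_j,\sigma_l](X_i)\prec\rho_2,\qquad\sum_{0<i<N}|\mu_i-\mu_{i-1}|\prec\lambda .
\end{equation}

The first relation holds by construction. For the second, we show by descending induction that $\mu^k_i\ZZ_k(z_i)\prec\rho_k$. This is clear for $k=r$. Assume it for $k+1$. As $\ZZ_k$ is a submatrix of $\ZZ_{k+1}$, we get
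\begin{equation}\label{ind}
\mu^k_i-\mu^{k+1}_i\prec\rho_{k+1},\qquad\text{and hence}\qquad\mu^k_i\ZZ_{k+1}(z_i)\prec\rho_{k+1}.
\end{equation}
Now \eqref{dZdisc}, \eqref{mart} and \eqref{rel} give
\begin{equation}\label{ind2}
\mu^k_i\ZZ_k(z_i)=\sum_{[i]_k\le a<i}\mu^k_a\big(\ZZ_k(z_{a+1})-\ZZ_k(z_a)\big)\prec\rho_{k+1}\sqrt{s_k}+s_k\lesssim\rho_k .
\end{equation}
This closes the induction, and \eqref{ind} with $k=1$ is the second relation in \eqref{cert}.

For the third, let $0<i<N$ and let $k\le r-1$ be maximal such that $t_i$ is a multiple of $s_k$. Put $i'=[i-1]_k$. Then $\mu^{k+1}_a$ takes the same value $\mu'$ for all $i'\le a\le i$, and
\[
\mu^k_{i-1}-\mu^k_i=\mu'\big(\ZZ_k(z_i)-\ZZ_k(z_{i'})\big)\ZZ_k^+(z_i)+\mu'\ZZ_k(z_{i'})\big(\ZZ^+_k(z_i)-\ZZ^+_k(z_{i'})\big).
\]
The first term is $O_\prec(\rho_k)$ by the argument of \eqref{ind2}. The second is $O_\prec(\rho_{k+1}\sqrt{s_k})=O_\prec(\rho_k)$ by \eqref{zinc}. Since \eqref{ind} also gives $\mu_a-\mu_a^k\prec\rho_k$ for all $a$, we conclude that $\mu_i-\mu_{i-1}\prec\rho_k$. There are at most $\ell/s_k$ such indices $i$, and $\rho_k\ell/s_k=\lambda$. This proves \eqref{cert}.

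\textbf{Step 3: Comparing the two copies over one step.} A tilde marks the objects built in the same way from $\tilde W$. From now on, estimates that involve both copies are asserted on $\Omega_n$. Put $Y_i=\tilde X_i-X_i$. By Lemma \ref{lem:error}, $Y_i\prec\eps$. Summation by parts, \eqref{cert} and $K_N-\Id\prec\sqrt\ell$ give
\begin{equation}\label{abel}
\nu Y_N=\sum_{i<N}\mu_i(K_{i+1}Y_{i+1}-K_iY_i)+O_\prec(\lambda\eps).
\end{equation}

Let $\mathcal A^{jl}_i=\int_{t_i}^{t_{i+1}}[(W^j_t-W^j_{t_i})\dd W^l_t-(W^l_t-W^l_{t_i})\dd W^j_t]$. With all coefficients evaluated at $X_i$, Milstein's expansion reads
\begin{equation}\label{milstein}
X_{i+1}-X_i=\big(b-\tfrac12V_{jj}\big)s+\sigma_j\beta^j_i+\tfrac12V_{jl}\beta^j_i\beta^l_i+B_i+B'_i+O(s^2),
\qquad B_i=\tfrac14[\sigma_j,\sigma_l]\mathcal A^{jl}_i .
\end{equation}
Here $O(s^2)$ is the conditional mean of the remainder of the expansion, and $B'_i$ is its centered part, which has $L^p$ norms $O(s^{3/2})$ (see \cite{MT}, Chapter 1).

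Subtract \eqref{milstein} from its analogue for $\tilde X$, and put $y_i=\tilde\beta_i-\beta_i$. At first order we find $\sigma_j(X_i)y^j_i\prec\eps$. By linear independence, $y_i\prec\eps$. Using this and $s\lesssim\eps$, we obtain
\begin{align*}
Y_{i+1}-Y_i={}&\beta^j_i(\nabla\sigma_j)Y_i+\sigma_jy^j_i+\tfrac12(V_{jl}+V_{lj})\beta^j_iy^l_i\\
&+(\tilde B_i-B_i)+(\tilde B'_i-B'_i)+O_\prec(\eps^2).
\end{align*}
In particular $Y_{i+1}=Y_i+\sigma_ly^l_i+\tilde B_i-B_i+O_\prec(\eps\sqrt s)$, so that
\[
\mathsf m_iY_{i+1}=\beta^j_i(\nabla\sigma_j)Y_i+V_{lj}\beta^j_iy^l_i+\beta^j_i(\nabla\sigma_j)(\tilde B_i-B_i)+O_\prec(\eps s).
\]
In front of $\tilde B_i$ we may replace $\beta^j_i\nabla\sigma_j(X_i)$ by $\tilde\beta^j_i\nabla\sigma_j(\tilde X_i)$, at a cost $O_\prec(\eps s)$. Define
\[
\chi_i=B_i+B'_i-\beta^j_i\nabla\sigma_j(X_i)B_i .
\]
These are martingale differences for the filtration of $W$, because $\mathcal A_i$ is centered and $\beta_i\otimes\mathcal A_i$ is odd in the increments of $W$. Subtracting the expansion of $\mathsf m_iY_{i+1}$ from that of $Y_{i+1}-Y_i$, we arrive at
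\[
K_{i+1}Y_{i+1}-K_iY_i=K_i\Big(\sigma_jy^j_i+\tfrac12[\sigma_j,\sigma_l]\beta^j_iy^l_i+\tilde\chi_i-\chi_i\Big)+O_\prec(\eps^2).
\]
Insert this into \eqref{abel} and apply \eqref{cert}. By \eqref{rel}, $N\rho_2\sqrt s\,\eps=\lambda\eps$ and $N\eps^2\asymp\eps\sqrt\ell\le\lambda\eps$. Therefore
\[
\nu Y_N=\sum_{i<N}q_i(\tilde\chi_i-\chi_i)+O_\prec(\lambda\eps).
\]
Apply \eqref{mart} separately to $B_i$, using \eqref{cert}, and to $\chi_i-B_i$. This gives
\[
\sum_{i<N}q_i\chi_i\prec(\rho_2s+s^{3/2})\sqrt N\lesssim\rho_1\sqrt\ell\asymp\lambda\eps .
\]
The sum $\sum_{i<N}\tilde q_i\tilde\chi_i$ has the same law, so it obeys the same bound. Thus \eqref{rigid} will follow from
\begin{equation}\label{last}
\sum_{i<N}(q_i-\tilde q_i)\tilde\chi_i\prec\eps\ell .
\end{equation}

\textbf{Step 4: Proof of \eqref{last}.} The weights $q_i$ need not be adapted to $\tilde W$, so \eqref{mart} does not apply directly. By the definition of $K$,
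\[
K_{i+1}\tilde K_{i+1}^{-1}-K_i\tilde K_i^{-1}=K_i(\tilde{\mathsf m}_i-\mathsf m_i)\tilde K_{i+1}^{-1}
=K_i\,\mathsf M(X_i)[Y_{i+1}-Y_i]\,\tilde K_{i+1}^{-1}+O_\prec(\eps\sqrt s).
\]
Set $H_i=K_i\tilde K_i^{-1}-\Id-K_i\,\mathsf M(X_i)[Y_i]\,\tilde K_i^{-1}$. Then $H_0=0$, and the last display and \eqref{zinc} give $H_{i+1}-H_i\prec\eps\sqrt s$. Consequently,
\begin{equation}\label{TV}
\sum_{i<N}|H_{i+1}-H_i|\prec N\eps\sqrt s\asymp\sqrt{s\ell},\qquad z_i-\tilde z_i=(0,H_i\tilde K_i)+O_\prec(\eps).
\end{equation}
By construction, $q_i$ is a fixed smooth function of $(z_{[i]_1},\ldots,z_{[i]_{r-1}})$. Expand this function around $(\tilde z_{[i]_1},\ldots,\tilde z_{[i]_{r-1}})$. Since $|H_i|^2\prec s\ell\lesssim\eps$, we get
\[
q_i-\tilde q_i=\sum_{k=1}^{r-1}L_{k,i}(H_{[i]_k})+O_\prec(\eps),
\]
where $L_{k,i}\prec1$ are linear maps determined by $\tilde W$ up to time $t_i$.

As $\tilde\chi_i\prec s$, the remainder contributes $O_\prec(N\eps s)=O_\prec(\eps\ell)$ to \eqref{last}. For each fixed matrix $E$, \eqref{mart} in the filtration of $\tilde W$ shows that all the partial sums of $\sum_iL_{k,i}(E)\tilde\chi_i$ are $O_\prec(\sqrt{s\ell})$. Write $H$ in a basis of matrices and sum by parts. By \eqref{TV},
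\[
\sum_{i<N}L_{k,i}(H_{[i]_k})\tilde\chi_i\prec s\ell\lesssim\eps\ell .
\]
This proves \eqref{last}, and with it the theorem.
\end{proof}

\subsection{Some fundamental estimates}

It remains to prove the two general lemmas used for the upper bound. The first is a splitting into a Skorokhod integral and a trace, of the kind used in \cite{Sauri,NNT}.

\begin{lemma}\label{lem:quad}
Let $\mathcal Q$ be a family of disjoint subintervals of $[0,\ell]$ of length $s$. For $Q\in\mathcal Q$, let $e_Q,e'_Q\in\HH$ be deterministic, supported in $Q$ and bounded by $(3/s)^{1/2}$. If $F_Q=\OO(a)$ and $D_{e'_Q}D_{e_Q}F_Q=\OO(a')$ uniformly in $Q$, then
\[
\sum_{Q\in\mathcal Q}F_Q\big(W(e_Q)W(e'_Q)-\langle e_Q,e'_Q\rangle_\HH\big)=\OO\big(a\sqrt{\ell/s}+a'\ell/s\big).
\]
\end{lemma}

\begin{proof}
The factor multiplying $F_Q$ equals $\delta(W(e'_Q)e_Q)$. Two applications of the product rule in \eqref{ibp} show that the sum is
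\[
\delta(u)+\sum_{Q\in\mathcal Q}D_{e'_Q}D_{e_Q}F_Q,\qquad u=\sum_{Q\in\mathcal Q}\big(F_QW(e'_Q)\,e_Q+(D_{e_Q}F_Q)\,e'_Q\big).
\]
The supports are disjoint, so $u_t=\OO(a/\sqrt s)$ for each $t\le\ell$. Hence $u$ and $\delta(u)$ are $\OO(a\sqrt{\ell/s})$. The trace has at most $\ell/s$ terms, each of them $\OO(a')$.
\end{proof}

The second lemma rests on the superposition principle (\cite{AGS}, Theorem 8.2.1), which we recall. Let $(\mu_\theta)_{\theta\in[0,1]}$ be a weakly continuous family of probability measures on a Euclidean space. Suppose that $\partial_\theta\mu_\theta+\operatorname{div}(v_\theta\mu_\theta)=0$ in the sense of distributions, for a Borel field $v$ with $\int_0^1\int|v_\theta|^2\dd\mu_\theta\dd\theta<\infty$. Then there is a random absolutely continuous curve $\omega$ such that $\omega_\theta$ has law $\mu_\theta$ for each $\theta$, and $\dot\omega_\theta=v_\theta(\omega_\theta)$ for almost every $\theta$.

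\begin{lemma}\label{lem:transport}
Let $X$, $U$ and $\Xi^\theta$, $\theta\in[0,1]$, be random vectors in a Euclidean space, with moments of all orders and with $\Xi^\theta$ polynomial in $\theta$. Suppose that
\[
\E\big(\nabla F(X-\theta U)\cdot\Xi^\theta\big)=0
\]
for all $\theta$ and all smooth compactly supported $F$. Then there is a coupling $(Y,Y')$ of $X$ and $X-U$ such that, for every linear map $L$ and every $p\geq1$,
\[
\|L(Y-Y')\|_p\le\sup_{0\le\theta\le1}\|L(U-\Xi^\theta)\|_p .
\]
\end{lemma}

\begin{proof}
Let $\mu_\theta$ be the law of $X-\theta U$, and let $v_\theta(y)$ be a jointly Borel version of $\E(\Xi^\theta-U\mid X-\theta U=y)$. By assumption, for almost every $\theta$,
\[
\frac{\dd}{\dd\theta}\int F\dd\mu_\theta=\E\big(\nabla F(X-\theta U)\cdot(\Xi^\theta-U)\big)=\int\nabla F\cdot v_\theta\,\dd\mu_\theta .
\]
So the superposition principle applies, and we take $(Y,Y')=(\omega_0,\omega_1)$. By the inequalities of Minkowski and Jensen,
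\[
\|L(Y-Y')\|_p\le\int_0^1\|Lv_\theta(\omega_\theta)\|_p\dd\theta\le\int_0^1\|L(U-\Xi^\theta)\|_p\dd\theta .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJK1}
A.~Alfonsi, B.~Jourdain, and A.~Kohatsu-Higa.
\newblock Pathwise optimal transport bounds between a one-dimensional diffusion and its Euler scheme.
\newblock {\em The Annals of Applied Probability}, 24(3):1049--1080, 2014.

\bibitem{AJK2}
A.~Alfonsi, B.~Jourdain, and A.~Kohatsu-Higa.
\newblock Optimal transport bounds between the time-marginals of a multidimensional diffusion and its Euler scheme.
\newblock {\em Electronic Journal of Probability}, 20(70):1--31, 2015.

\bibitem{AGS}
L.~Ambrosio, N.~Gigli, and G.~Savar\'e.
\newblock {\em Gradient Flows in Metric Spaces and in the Space of Probability Measures}.
\newblock Birkh\"auser, 2nd edition, 2008.

\bibitem{BT}
V.~Bally and D.~Talay.
\newblock The law of the Euler scheme for stochastic differential equations. I. Convergence rate of the distribution function.
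\newblock {\em Probability Theory and Related Fields}, 104:43--60, 1996.

\bibitem{CG}
E.~Cl\'ement and A.~Gloter.
\newblock An application of the KMT construction to the pathwise weak error in the Euler approximation of one-dimensional diffusion process with linear diffusion coefficient.
\newblock {\em The Annals of Applied Probability}, 27(4):2419--2454, 2017.

\bibitem{CMT}
A.~B. Cruzeiro, P.~Malliavin, and A.~Thalmaier.
\newblock Geometrization of Monte-Carlo numerical analysis of an elliptic operator: strong approximation.
\newblock {\em Comptes Rendus Math\'ematique}, 338:481--486, 2004.

\bibitem{Davie1}
A.~M. Davie.
\newblock KMT theory applied to approximations of SDE.
\newblock In {\em Stochastic Analysis and Applications 2014}, pages 185--201. Springer, 2014.

\bibitem{Davie2}
A.~M. Davie.
\newblock Pathwise approximation of stochastic differential equations using coupling.
\newblock Preprint, University of Edinburgh, 2015.

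\bibitem{FL}
G.~Flint and T.~Lyons.
\newblock Pathwise approximation of SDEs by coupling piecewise abelian rough paths.
\newblock arXiv:1505.01298, 2015.

\bibitem{HM}
M.~Hairer and J.~C. Mattingly.
\newblock Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing.
\newblock {\em Annals of Mathematics}, 164(3):993--1032, 2006.

\bibitem{JP}
J.~Jacod and P.~Protter.
\newblock Asymptotic error distributions for the Euler method for stochastic differential equations.
\newblock {\em The Annals of Probability}, 26(1):267--307, 1998.

\bibitem{KMT}
J.~Koml\'os, P.~Major, and G.~Tusn\'ady.
\newblock An approximation of partial sums of independent RV's, and the sample DF. I.
\newblock {\em Zeitschrift f\"ur Wahrscheinlichkeitstheorie und Verwandte Gebiete}, 32:111--131, 1975.

\bibitem{KP}
T.~G. Kurtz and P.~Protter.
\newblock Wong-Zakai corrections, random evolutions, and simulation schemes for SDE's.
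\newblock In {\em Stochastic Analysis}, pages 331--346. Academic Press, 1991.

\bibitem{Liu}
W.~Liu.
\newblock An approximation algorithm for nonholonomic systems.
\newblock {\em SIAM Journal on Control and Optimization}, 35(4):1328--1365, 1997.

\bibitem{MT}
G.~N. Milstein and M.~V. Tretyakov.
\newblock {\em Stochastic Numerics for Mathematical Physics}.
\newblock Springer, 2004.

\bibitem{NNT}
I.~Nourdin, D.~Nualart, and C.~A. Tudor.
\newblock Central and non-central limit theorems for weighted power variations of fractional Brownian motion.
\newblock {\em Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques}, 46(4):1055--1079, 2010.

\bibitem{Nualart}
D.~Nualart.
\newblock {\em The Malliavin Calculus and Related Topics}.
\newblock Springer, 2nd edition, 2006.

\bibitem{Sauri}
O.~Sauri.
\newblock The Euler scheme for fractional stochastic delay differential equations with additive noise.
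\newblock arXiv preprint, 2024.

\bibitem{TT}
D.~Talay and L.~Tubaro.
\newblock Expansion of the global error for numerical schemes solving stochastic differential equations.
\newblock {\em Stochastic Analysis and Applications}, 8(4):483--509, 1990.

\bibitem{Villani}
C.~Villani.
\newblock {\em Optimal Transport: Old and New}.
\newblock Springer, 2009.

\end{thebibliography}

\end{document}
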